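\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\St}{\mathcal S}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\A}{\mathsf A}
\newcommand{\uu}{\mathbf u}
\newcommand{\om}{\omega}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
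\newcommand{\les}{\lesssim}
\newcommand{\wk}[1]{{:}#1{:}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}

\begin{document}

\title[Cubic wave dynamics on three-manifolds]{Invariant Gibbs dynamics for the cubic wave equation on compact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the hyperbolic $\Phi^4_3$-model on an arbitrary three-dimensional compact Riemannian manifold without boundary. (i)~The frequency truncated Gibbs measures converge to a measure which is singular with respect to the free field. (ii)~The corresponding solutions of the renormalized cubic wave equation converge, globally in time, to a measurable flow which preserves this measure. (iii)~The same holds for the damped equation driven by space-time white noise.

These are the three-dimensional counterparts of the results of Oh, Robert, and Tzvetkov on surfaces. In dimension three, the cubic Gibbs dynamics had been constructed on the flat torus, without noise, by Bringmann, Deng, Nahmod, and Yue. Our proof uses neither Fourier series nor a paracontrolled ansatz. Its main ingredients are a reduction of wave diagrams to static ones, a commutator estimate for the Liouville equation, and an induction on scales for the linearized flow.
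\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear wave equations}
Let $(\M,\mathfrak g)$ be a smooth, compact, connected, three-dimensional Riemannian manifold without boundary. This paper is about the defocusing cubic wave equation
\begin{equation}\label{NLW}
\dt^2u+\nu\dt u+(1-\Delta_{\mathfrak g})u+u^3=\sqrt{2\nu}\,\xi,\qquad (t,x)\in\R_+\times\M,
\end{equation}
for a real-valued $u$. Here $\nu\in\{0,1\}$, and $\xi=\dt W$ is the space-time white noise associated with a cylindrical Wiener process $W$ on $L^2(\M)$. The choice $\nu=0$ gives the deterministic nonlinear wave equation, and $\nu=1$ gives the stochastic damped one. We treat the two together, with initial data distributed according to the Gibbs measure.

\subsection{The $\Phi^4_3$-measure and its hyperbolic dynamics}
Both equations formally preserve
\[
\text{``}\,d\rho=Z^{-1}\exp\Big(-\int_\M \tfrac12(\dt u)^2+\tfrac12|\nabla u|^2+\tfrac12u^2+\tfrac14u^4\,dx\Big)\,du\,d(\dt u)\,\text{''},
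\]
the product of the $\Phi^4_3$-measure and a spatial white noise. In dimension two, the analogous invariance statement was proved on $\T^2$ in \cite{OT,GKOT}, and on every compact surface by Oh, Robert, and Tzvetkov \cite{ORT}. There, the Gibbs measure has a density with respect to a Gaussian measure, and a first order expansion in the style of Bourgain \cite{Bo} solves the local problem.

Both features are lost in dimension three. The $\Phi^4_3$-measure, which goes back to Glimm and Jaffe \cite{GJ}, needs a second renormalization and is singular with respect to the free field \cite{BG2}. After works on quadratic \cite{GKO,OOT} and Hartree \cite{Br} nonlinearities, Bringmann, Deng, Nahmod, and Yue \cite{BDNY} constructed the invariant dynamics for \eqref{NLW} with $\nu=0$ on $\T^3$. Their proof combines a paracontrolled ansatz, lattice point counting, random tensors, and a cancellation between sextic stochastic objects, and it depends on Fourier series throughout. The case $\nu>0$ is recorded as open in \cite{BDL}, even on $\T^3$. On curved three-manifolds, Bailleul, Dang, Ferdinand, and T\^o \cite{BDFT} constructed the parabolic dynamics and an invariant measure for it, but did not treat the convergence of truncated Gibbs measures. We know of no earlier construction of the hyperbolic model on a curved closed three-manifold.

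\subsection{Renormalization}
Put $\om=\sqrt{1-\Delta_{\mathfrak g}}$ and $\HH^s=H^s(\M)\times H^{s-1}(\M)$, where $\|f\|_{H^s}=\|\om^sf\|_{L^2}$. Let $\{\varphi_n\}$ be a real orthonormal basis with $\om\varphi_n=\om_n\varphi_n$. Let $\Pi_K$ be the orthogonal projection onto $E_K=\mathrm{span}\{\varphi_n:\om_n\le K\}$, and $\Pi_K^\perp=1-\Pi_K$. We write $\mu$ for the centered Gaussian measure with Cameron--Martin space $\HH^1$. It is carried by $\HH^s$ for $s<-\frac12$.

Fix an even $\chi\in C_c^\infty([-2,2];[0,1])$ equal to $1$ on $[-1,1]$, and let $P_N=\chi(\om/N)$. With $C_N(x,y)$ the kernel of $P_N^2\om^{-2}$, set
\[
\sigma_N(x)=C_N(x,x),\qquad \gamma_N(x)=6\int_\M C_N(x,y)^3dy.
\]
As in \cite{ORT}, these counterterms depend on $x$; constants can also be used (Remark~\ref{REM:const}). Let $\wk{\phi^k}=H_k(\phi;\sigma_N)$, where $H_k$ is the $k$th Hermite polynomial, and define
\[
V_N(\phi)=\int_\M\tfrac14\wk{\phi^4}+\tfrac12\gamma_N\wk{\phi^2}\,dx,\qquad
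\NN(\phi)=\wk{\phi^3}+\gamma_N\phi,\qquad \NN'(\phi)=3\wk{\phi^2}+\gamma_N.
\]
The truncated Gibbs measure is $d\rho_N=Z_N^{-1}e^{-V_N(P_Nu)}d\mu$, and the truncated equation is
\begin{equation}\label{NLWN}
\dt^2u+\nu\dt u+\om^2u+P_N\NN(P_Nu)=\sqrt{2\nu}\,\xi .
\end{equation}
It splits into a Hamiltonian or Langevin system on $E_{2N}^2$ and a linear equation for the other modes. Hence it is globally well-posed and preserves $\rho_N$. We write $\vec u=(u,\dt u)$, and we denote the solution with data $\vec u_0$ by $\Phi_N(t)(\vec u_0,\xi)$.

\subsection{Main results}
Fix $s<-\frac12$. All limits in $N$ are taken along dyadic integers.

\begin{theorem}\label{THM:1}
The measures $\rho_N$ converge weakly on $\HH^s$ to a probability measure $\rho$, which is singular with respect to $\mu$. For every $\eps>0$, the images of $\rho$ and $\rho_N$ under $\Pi_N$ are at distance $O(N^{-\frac12+\eps})$ in total variation.
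\end{theorem}

Our main result is the following.

\begin{theorem}\label{THM:2}
Let $\nu\in\{0,1\}$. There is a Borel map $(\vec u_0,\xi)\mapsto\Phi(\cdot)(\vec u_0,\xi)\in C(\R_+;\HH^s)$ with the following properties.

\textup{(i)} Let $\vec u_{0,N}$ be any random variables, independent of $\xi$ and with laws $\rho_N$, which converge in probability in $\HH^s$ to some $\vec u_0$. Then, for every $T>0$,
\[
\Phi_N(\cdot)(\vec u_{0,N},\xi)\longrightarrow\Phi(\cdot)(\vec u_0,\xi)\quad\text{in probability in }C([0,T];\HH^s).
\]

\textup{(ii)} If $\vec u_0$ has law $\rho$ and is independent of $\xi$, then $\Phi(t)(\vec u_0,\xi)$ has law $\rho$ for all $t\ge0$.

\textup{(iii)} For such $\vec u_0$ and all $t,t'\geq0$, almost surely, $\Phi(t)(\vec u_0,\xi)$ is a function of $\vec u_0$ and $\nu\xi|_{[0,t]}$, and
$\Phi(t+t')(\vec u_0,\xi)=\Phi(t')\big(\Phi(t)(\vec u_0,\xi),\xi(t+\cdot)\big)$.

The measure $\rho$ and, up to null sets, the map $\Phi$ do not depend on $\chi$.
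\end{theorem}

\begin{remark}
(i) Sequences as in Theorem~\ref{THM:2}\,(i) exist by Theorem~\ref{THM:1}, so this property determines $\Phi$ almost everywhere. The limit is thus a strong solution in the probabilistic sense. It solves the renormalized equation in the sense that $P_N\NN(P_Nu_N)$ converges, as a space-time distribution, to $\sqrt{2\nu}\xi-(\dt^2+\nu\dt+\om^2)u$.

(ii) As in the global results of \cite{GKOT,ORT}, the truncated equation starts from its own Gibbs measure. In \cite{BDNY}, all truncated equations start from the same $\rho$-distributed data, the convergence is almost sure, and the limit is expanded in stochastic objects. We do not prove these refinements. Nor do we identify $\rho$ with the measure of \cite{BDFT}.
\end{remark}

\subsection{Scheme of the proof and organization}
We do not solve the limiting equation by a fixed point argument. We compare consecutive truncations, and we accept a loss $N^\eps$ in nearly every estimate. Logarithmic divergences then need not be cancelled in the dynamics. The value of $\gamma_N$ matters only in one static computation, Proposition~\ref{PROP:R}.

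In Sections~\ref{SEC:2} and~\ref{SEC:3} we estimate the stochastic objects in physical space. Up to logarithms, the covariance of the linear solution is at most $1/d(x,y)$ at all short times, and so is the time integral of the wave kernel. Every wave diagram is therefore dominated by a static one.

In Section~\ref{SEC:4} we construct $\rho$. Since $\NN'\ge-CN$, the measure $\rho_N$ is uniformly log-concave once the modes below $C\sqrt N$ are frozen. This gives a commutator estimate in the spirit of DiPerna and Lions \cite{DL}: the flows $\Phi_N$ and $\Phi_{2N}$ stay close as long as their linearizations are bounded on $\HH^{1/2}$ by a small power of $N$.

In Section~\ref{SEC:5} we show that the linearized flow is controlled, up to a factor $N^\eps$, by its block at frequencies below $N^\eps$. In Section~\ref{SEC:6} we prove the commutator estimate and deduce that this block hardly changes between the scales $\sqrt N$ and $N$. An induction on $N$ closes the argument, and stationarity makes it global in time.

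\section{Wave kernels and function spaces}\label{SEC:2}

Throughout, $N$ is large. For a random variable $Z$ and a deterministic $b$, both depending on $N$, we write $Z\prec b$ if $(\E|Z|^k)^{1/k}\le C_{k,\eps}N^\eps b$ for all $k\geq1$ and $\eps>0$. We use the same symbol in deterministic inequalities. Let $d=d(x,y)$ be the geodesic distance and $d_N=d+N^{-1}$. For dyadic $K\ge1$, let $Q_K=P_K-P_{K/2}$, and set $\|f\|_{\CC^a}=\sup_KK^a\|Q_Kf\|_{L^\infty}$.

\subsection{Kernel estimates}
Let $\om_\nu=(\om^2-\nu^2/4)^{1/2}$ and $\varpi\in\{\om,\om_\nu\}$. We recall Hadamard's description of the wave kernel \cite[Chapter 4]{Fr}, \cite{So}. There are $T_*\in(0,\frac14]$ and a smooth positive function $\alpha(x,y)=1+O(d^2)$ such that
\begin{equation}\label{Had}
\frac{\sin (t\varpi)}{\varpi}(x,y)=\frac{\alpha(x,y)}{4\pi t}\,\delta(t-d)+\mathbf 1_{d\le t}\,\alpha_1(t,x,y),\qquad 0<t\le2T_*,
\end{equation}
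where $\alpha_1$ is smooth on the closed cone. A smooth even function of $\varpi/K$ acts on \eqref{Had} as a convolution in time. This gives two standard consequences. For $\psi$ in a bounded subset of $C_c^\infty([\frac14,4])$, $K\ge1$, $|t|\le T_*$, and every $k$,
\begin{align}
|\psi(\varpi/K)e^{it\varpi}(x,y)|&\les_k K^3(1+K|t|)^{-1}\big(1+K\big||t|-d\big|\big)^{-k},\label{K1}\\
\psi(\varpi/K)\cos(t\varpi)(x,y)&=\alpha(x,y)\,k_{\psi,K}(t,d)+O(K),\label{K2}
\end{align}
where $k_{\psi,K}(t,|x|)$ is the kernel of $\psi(|\nabla|/K)\cos(t|\nabla|)$ on $\R^3$.

We shall use the operators
\begin{gather*}
C(t)=\frac{P_N^2}{\om^{2}}e^{-\frac\nu2|t|}\Big(\cos(t\om_\nu)+\frac\nu2\frac{\sin(|t|\om_\nu)}{\om_\nu}\Big),\qquad
\mathcal E(t)=P_N^2e^{-\frac\nu2t}\frac{\sin(t\om_\nu)}{\om_\nu},\\
U(t)=P_N^2\frac{\cos(t\om)}{\om},\qquad U_R(t)=(1-P_{R/2})^2U(t),\qquad \dot C=N\partial_NC_N,
\end{gather*}
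and we denote their kernels by the same letters. Note that $C(0)=C_N$. Put
\[
\mathsf e=(|t|+d_N)^{-1}\big(\big||t|-d\big|+N^{-1}\big)^{-1}.
\]
Summing \eqref{K1} over dyadic $K\les N$, we get for $|t|\le T_*$
\begin{equation}\label{K3}
\begin{gathered}
|C|\prec(|t|+d_N)^{-1},\qquad |C_N|\les d_N^{-1},\qquad |\dot C|\les_k N(1+Nd)^{-k},\\
|\mathcal E|+|U|\les\mathsf e,\qquad |U_R|\les\mathsf e\,\big(1+R\big||t|-d\big|\big)^{-1}.
\end{gathered}
\end{equation}
In particular, $\sigma_N\les N$ and $|\gamma_N|\les\log N$. A direct integration gives
\begin{equation}\label{K4}
\int_{|t|\le T}\mathsf e\,dt\prec\min(d_N^{-1},Td_N^{-2}),\qquad T\le T_*.
\end{equation}

\begin{lemma}\label{LEM:av}
Let $I$ be an interval with $|I|\le\tau\le T_*$, and let $L=\tau^{-2}\le R\le N$. Let $\KK$ and $\KK_R$ be the operators on $L^2(I\times\M)$ whose kernels are the pointwise products $(UC)(t-t',x,y)$ and $(U_RC)(t-t',x,y)$. Then $\|\KK\|\prec|I|$ and $\|\Pi_L^\perp\KK_R\|\prec\tau^2$.
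\end{lemma}

\begin{proof}
The first bound follows from Schur's test, \eqref{K3}, \eqref{K4}, and $\int d_N^{-3}dy\prec1$. For the second, the region $d>2\tau$ contributes $\prec\tau(R\tau)^{-1}\le\tau^2$ in the same way.

Summing \eqref{K2} shows that $U_R$ and $C$ both have the form $\alpha\cdot(\text{function of }t,d)+O(\log N)$. Since $\alpha=1+O(d^2)$, we get $U_RC=\alpha k(t,d)+k'$ with $|k|\prec\mathsf e/d_N$ and $|k'|\prec\mathsf e$. On $d\le2\tau$, the kernel $k'$ contributes $\prec\int_{d\le2\tau}d^{-1}dy\les\tau^2$. By \eqref{Had}, at fixed $t$ the kernel $\alpha k(t,d)\mathbf 1_{d\le2\tau}$ equals
\[
\int_0^{2\tau}4\pi r\,k(t,r)\Big(\frac{\sin(r\om)}{\om}-\mathbf 1_{d\le r}\,\alpha_1(r)\Big)dr .
\]
After composition with $\Pi_L^\perp$, the operator in parentheses has norm $\les L^{-1}+r^3\les\tau^2$. Finally, $\iint r|k(t,r)|\,dr\,dt\prec1$ by \eqref{K4}.
\end{proof}

\subsection{Product estimates}

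\begin{lemma}
Let $0<a<2$ and $g,h,g_i\in E_{2N}$. Then
\begin{align}
\Big|\int fgh\Big|&\prec\|f\|_{\CC^{-a}}\big(\|g\|_{H^a}\|h\|_{L^2}+\|g\|_{L^2}\|h\|_{H^a}\big),\label{P1}\\
\Big|\int fg_1g_2g_3\Big|&\prec\|f\|_{\CC^{-1/2}}\sum_i\|g_i\|_{H^{1/2}}\prod_{j\ne i}\|g_j\|_{L^4},\label{P2}\\
\|fg\|_{\CC^{-1}}&\prec\|f\|_{\CC^{-1/2}}\|g\|_{H^1}.\label{P3}
\end{align}
\end{lemma}

\begin{proof}
Let $G=\prod g_i$ with $g_i\in E_K$, and let $1<p_i<\infty$ with $\sum1/p_i=1$. The Leibniz rule and Bernstein's inequality give $\|\om^2G\|_{L^1}\les K^2\prod\|g_i\|_{L^{p_i}}$. Pair $Q_{K'}f$ with $G$ when $K'\le K$, and $\om^{-2}Q_{K'}f$ with $\om^2G$ when $K'>K$. This yields
\[
\Big|\int fG\Big|\les K^a\|f\|_{\CC^{-a}}\prod\|g_i\|_{L^{p_i}}.
\]
A dyadic decomposition now gives \eqref{P1}, and also \eqref{P2} if the factor of highest frequency is placed in $L^2$. For \eqref{P3}, test $fg$ against $Q_K(x,\cdot)$, whose norms in $L^{6/5}$ and $L^2$ are $O(K^{1/2})$ and $O(K^{3/2})$. Place $P_Kg$ in $L^6$ and the higher dyadic pieces of $g$ in $L^2$.
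\end{proof}

We also use the product rule $\|fg\|_{\CC^{-1/2}}\les\|f\|_{\CC^{-1/2}}\|g\|_{\CC^1}$; see \cite[Section 2]{ORT}.

\subsection{Function spaces}
Let $X$ be the space $E_{2N}^2$ with the norm of $\HH^{1/2}$. Let $S(t)$ be the group of isometries of $X$ which solves $\dt^2g+\om^2g=0$. A \emph{unit wave} is such a solution $g$ with data in the unit ball of $X$. Since $S(t)$ is symplectic,
\begin{equation}\label{dual}
\Big\|\int_IS(-t)(0,f)\,dt\Big\|_X=\sup_{h\text{ unit wave}}\Big|\int_I\jb{f,h}dt\Big| .
\end{equation}
Let $p\in[\frac32,2)$, to be chosen later, and let $[\,\cdot\,]_{p,I}$ be the $p$-variation seminorm of an $X$-valued path on an interval $I$, $|I|\le1$. For an arbitrary continuous pair $\vec w=(w,w^1)$, set
\begin{gather*}
\|\vec w\|_{\XX(I)}=\sup_I\|\vec w\|_X+[S(-t)\vec w]_{p,I},\qquad
\|f\|_{\YY(I)}=\Big[\int^tS(-t')(0,f)dt'\Big]_{p,I},\\
\|w\|_{\St(I)}=\|w\|_{L^\infty(I;H^{1/2})}+\|w\|_{L^4(I\times\M)}.
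\end{gather*}
The norm of $\YY$ is subadditive under subdivision of $I$. For a function $V(t,x)$, we write $\|V\|_{\LL(I)}$ for the norm of $\vec w\mapsto P_N(VP_Nw)$ from $\XX(I)$ to $\YY(I)$.

\begin{lemma}\label{LEM:X}
\textup{(i)} For $t_0\in I$, we have
\[
\|(w,\dt w)\|_{\XX}\le\|(w,\dt w)(t_0)\|_X+2\|(\dt^2+\om^2)w\|_{\YY}.
\]
Moreover, $\|f\|_{\YY}\le\|f\|_{L^1H^{-1/2}}$, $\|w\|_{\St}\les\|\vec w\|_{\XX}$, and $\|P_Nf\|_{\YY}\les\|f\|_{L^{4/3}(I\times\M)}$.

\textup{(ii)} If $w_1,w_2$ take values in $E_{2N}$, then
\[
\|P_N(fw_1w_2)\|_{\YY}\prec|I|^{1/2}\|f\|_{L^\infty\CC^{-1/2}}\|w_1\|_{\St}\|w_2\|_{\St}.
\]

\textup{(iii)} Let $B(t)$ be operators on $E_{2N}$ with $|\int_J\jb{Bg,h}dt|\le b|J|^{1/p}$ for all intervals $J\subset I$ and all unit waves $g,h$. Then $\|Bw\|_{\YY}\le C_p\,b\,|I|^{1/2}\|\vec w\|_{\XX}$.
\end{lemma}

\begin{proof}
The first two bounds in (i) are immediate. Unit waves are bounded in $L^4([0,1]\times\M)$ by the Strichartz estimate \cite{MSS}. This bound transfers to $\XX$ through the embedding $V^2\subset U^4$ of \cite{HHK}. With \eqref{dual}, it also gives the last bound in (i).

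For (ii), \eqref{dual} and \eqref{P2} bound the increment over $J\subset I$, up to a factor $\prec1$, by
\[
|J|^{1/2}\|f\|_{L^\infty\CC^{-1/2}}\big(\|w_1\|_{\St(I)}\|w_2\|_{L^4(J\times\M)}+\|w_2\|_{\St(I)}\|w_1\|_{L^4(J\times\M)}\big).
\]
We sum this in $\ell^{4/3}$ over a partition by H\"older's inequality.

In (iii), the operator-valued path $\int^tS(-t')\big(\begin{smallmatrix}0&0\\B&0\end{smallmatrix}\big)S(t')dt'$ has $p$-variation at most $b|I|^{1/p}$. Since $p<2$, Young's inequality for Stieltjes integrals \cite{Yo} gives the claim.
\end{proof}

\section{Probabilistic estimates}\label{SEC:3}

\subsection{Probabilistic tools}
The random variables in this section are polynomials of bounded degree in Gaussian variables. By hypercontractivity, a second moment bound gives a bound in the sense of $\prec$. The objects below depend on $t$, $x$, and the endpoints of $I$ with Lipschitz constants $\prec N^C$. Using a net of polynomial size, we may therefore take suprema over these parameters. We do so without further comment.

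The first lemma is a form of the classical power counting bound.

\begin{lemma}\label{LEM:graph}
Consider a multigraph on $\{0,\dots,n\}$ without loops, in which all degrees are at most four and no two vertices are joined by four edges. Then
\[
\sup_{x_0}\int_{\M^n}\prod_{\text{edges }ij}d_N(x_i,x_j)^{-1}dx_1\cdots dx_n\les(\log N)^n.
\]
\end{lemma}

\begin{proof}
Any $k\ge3$ vertices span at most $2k\le3(k-1)$ edges, and any two span at most three. By the theorem of Nash-Williams \cite{NW}, the edges can be partitioned into three forests. By H\"older's inequality, it suffices to integrate $\prod d_N^{-3}$ over a forest. We do this one leaf at a time.
\end{proof}

The second lemma is the non-commutative Khintchine inequality for chaoses \cite{HP}. Bounds of this type were brought to dispersive equations in \cite{DNY}. For a tensor $\A(g,h,i,j)$, let $\|\A\|_{gi|hj}$ be its norm as a matrix with rows $(g,i)$ and columns $(h,j)$, and similarly for other splittings.

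\begin{lemma}\label{LEM:NCK}
Let $g,h$ range over an orthonormal basis of $X$, and let $\mathsf g_i$ be independent standard Gaussian variables. Then the operator norm of the matrix $\sum_{i,j}\A(\cdot,\cdot,i,j)(\mathsf g_i\mathsf g_j-\delta_{ij})$ is
\[
\prec\max\big(\|\A\|_{g|hij},\|\A\|_{h|gij},\|\A\|_{gi|hj},\|\A\|_{gj|hi}\big).
\]
\end{lemma}

Indeed, after decoupling, the inequality holds in each Schatten class of finite order $k\geq 2$, with a constant depending only on $k$. The Hilbert--Schmidt norm of $\A$ is at most $(\dim X)^{1/2}\|\A\|_{g|hij}$, so passing to operator norms costs $N^{C/k}$.

\subsection{Stochastic objects}
Let $\vec Z_\lambda=(Z_\lambda,Z'_\lambda)$, $0\le\lambda\le1$, be a standard Brownian motion in $E_{2N}^2$ for the inner product of $\HH^1$, independent of $\xi$. Put $\zeta_\lambda=P_NZ_\lambda$, with Wick powers taken with variance $\lambda\sigma_N$, and
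\[
\Upsilon_\lambda=\om^{-2}P_N\int_0^\lambda\wk{\zeta_{\lambda'}^3}\,d\lambda',\qquad\Upsilon=\Upsilon_1.
\]
Let $\Psi$ solve the linear part of \eqref{NLWN} on $E_{2N}$ with data $\vec Z_1$, and put $z=P_N\Psi$. This is a stationary Gaussian process with covariance $C(t-t',x,y)$. Let $\widetilde Y$ solve $(\dt^2+\nu\dt+\om^2)\widetilde Y=P_N\wk{z^3}$ with data $(\Upsilon,0)$. We define
\begin{gather}
Y(t)=P_N\widetilde Y(t)=C(t)\int_0^1\wk{\zeta_\lambda^3}\,d\lambda+\int_0^t\mathcal E(t-t')\wk{z^3}(t')\,dt',\label{Y}\\
\mathsf f=\NN(z-Y)-\wk{z^3}=-3\wk{z^2}Y+3zY^2-Y^3+\gamma_N(z-Y).\notag
\end{gather}

\begin{proposition}\label{PROP:obj}
Uniformly over $t\in[0,T_*]$ and intervals $I\subset[0,T_*]$, we have $\|\wk{z^k}\|_{L^\infty}\prec N^{k/2}$ for $k\le3$, and
\begin{gather}
\|Y\|_{L^\infty}+\|z\|_{\CC^{-1/2}}+\|zY\|_{\CC^{-1/2}}+\|\wk{z^2}\|_{\CC^{-1}}\prec1,\label{O1}\\
\|P_N\wk{z^3}\|_{H^{-3/2}}+\|\Upsilon\|_{H^{1/2}}+\|P_N\mathsf f\|_{H^{-1}}\prec1,\label{O2}\\
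\Big\|\int_IS(-t)(0,P_N\mathsf f)\,dt\Big\|_X\prec|I|^{1/2}.\label{O3}
\end{gather}
\end{proposition}

\begin{proof}
The first claim follows from $\sigma_N\les N$. For the others, we insert \eqref{Y} and expand second moments by Wick's theorem. Each factor $Y(t,x)$ creates a vertex $y$, which carries a Wick cube and a parameter $\lambda$ or $t'$. No contraction joins a vertex to itself, and by \eqref{K3} each contraction is $\prec d_N^{-1}$ uniformly in all parameters. Once this bound is used, the parameter of $y$ occurs only in the kernel joining $y$ to $x$. Its integral is $\prec d_N(x,y)^{-1}$ by \eqref{K3} and \eqref{K4}. We are left with integrals as in Lemma~\ref{LEM:graph}, in which each cube gives a vertex of degree four. This proves $Y(t,x)\prec1$.

The square of the left-hand side of \eqref{O3} is
\[
\int_{(I\times\M)^2}U(t-t',x,x')\,\mathsf f(t,x)\,\mathsf f(t',x').
\]
After the above reduction, the integral in $t'$ turns $U$ into one more edge $xx'$, and the integral in $t$ gives $|I|$. The vertices $x,x'$ have degree at most four. Each of them carries at most two factors $z$, so there is no quadruple edge. Lemma~\ref{LEM:graph} gives \eqref{O3}. The same argument with $C_N$ in place of $U$ bounds $\|P_N\mathsf f\|_{H^{-1}}$.

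For $K\le N$ and $j\in\{1,2\}$, \eqref{K1} gives
\[
|Q_K(x_0,x)Q_K(x_0,x')|\les K^3(1+Kd(x_0,x))^{-4}\cdot K^{3-j}d_N(x,x')^{-j}.
\]
The first factor is bounded in $L^1(dx)$, and the second adds $j$ edges $xx'$. We take $j=2$ for $z$ and $zY$, and $j=1$ for $\wk{z^2}$. Lemma~\ref{LEM:graph} then bounds the second moments of $Q_Kz$, $Q_K(zY)$, and $Q_K\wk{z^2}$ at $x_0$ by $K$, $K$, and $K^2$, up to factors $\prec1$. For $K>N$ the $L^\infty$-bounds suffice. This proves \eqref{O1}.

Finally, $\E\jb{\wk{z^3},\varphi_n}^2\prec1$ by Schur's test, and $\sum_{\om_n\le2N}\om_n^{-3}\prec1$ by Weyl's law. The same holds for $\zeta_\lambda$, which completes \eqref{O2}.
\end{proof}

\subsection{Estimate on the random operator}
Multiplication by $\wk{z^2}$ is not small on waves of high frequency, because the product of $z$ and such a wave can have low frequency. We now isolate this interaction. Fix $0<\kappa<\frac1{20}$, and let
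\begin{equation}\label{par}
\tau=N^{-\kappa},\qquad L=\tau^{-2},\qquad R=\tau^{-20}.
\end{equation}
Define $B(t)g=P_N(\wk{z^2}P_Ng)$, $\Gamma(t)g=\Pi_L(zP_N\Pi_R^\perp g)$, and $B_0=2\Gamma^*\Gamma$, with the adjoint taken in $L^2$.

\begin{proposition}\label{PROP:op}
Uniformly over intervals $I\subset[0,\tau]$,
\begin{gather}
\sup_{g,h}\Big|\int_I\jb{Bg,h}dt\Big|\prec|I|^{1/2},\label{B1}\\
\sup_{g,h}\Big|\int_I\jb{(\Pi_R^\perp B\Pi_R^\perp-B_0)g,h}dt\Big|\prec\tau|I|^{1/2},\label{B2}
\end{gather}
where $g,h$ range over unit waves. Moreover, there is $C_0$, independent of $\kappa$, such that
\begin{equation}\label{B3}
\Big(\sup_{t\le\tau}\|B_0(t)\|_{H^{1/2}\to H^{-1/2}}-C_0\log N\Big)_+\prec\tau .
\end{equation}
\end{proposition}

\begin{proof}
Write $z=\sum\mathsf g_ie_i(t,x)$, so that $\sum e_i\otimes e_i=C$. Let $\tilde g=P_Ng$ in the case of \eqref{B1}, and $\tilde g=P_N\Pi_R^\perp g$ in the case of \eqref{B2}. The bilinear form $\iint\wk{z^2}\tilde g\tilde h$ is the chaos associated with
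\[
\A(g,h,i,j)=\int_I\int_\M e_ie_j\tilde g\tilde h .
\]
The sum of $P_Nh\otimes P_Nh$ over an orthonormal basis of $X$ is $U$. By Schur's test,
\[
\sum_{h,i,j}|\A(g,h,i,j)|^2\le\int_{(I\times\M)^2}UC^2\,\tilde g\otimes\tilde g\prec\|\tilde g\|_{L^2(I\times\M)}^2 .
\]
Hence $\|\A\|_{g|hij}=\|\A\|_{h|gij}\prec|I|^{1/2}$, with an extra factor $R^{-1/2}$ in the second case.

Let $\mathcal T:X\otimes\ell^2\to L^2(I\times\M)$ send $(g,i)$ to $e_i\tilde g$. For the splitting $gi|hj$ we have $\A=\mathcal T^*\mathcal T$. In the first case $\mathcal T\mathcal T^*=\KK$, and \eqref{B1} follows from Lemmas~\ref{LEM:av} and~\ref{LEM:NCK}.

In the second case, $\mathcal T\mathcal T^*\le\KK_R\le\KK$. Put $M_{n,t}(g,i)=\jb{\varphi_n,e_i(t)\tilde g(t)}$ and
\[
\A^0(g,h,i,j)=\sum_{\om_n\le L}\int_IM_{n,t}(g,i)M_{n,t}(h,j)\,dt,\qquad\A^1(g,h,i,j)=\A^0(g,h,j,i).
\]
Then $\A-\A^0=\mathcal T^*\Pi_L^\perp\mathcal T$, so Lemma~\ref{LEM:av} gives
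\[
\|\A-\A^0\|_{gi|hj}=\|\A-\A^1\|_{gj|hi}\prec\min(|I|,\tau^2)\le\tau|I|^{1/2}.
\]
At fixed $t$, the map $c\mapsto\sum c_ie_i(t)$ is a contraction from $\ell^2$ to $H^1$. Also $\|\varphi_n\|_{C^1}\les L^3$ for $\om_n\le L$. Thus $\|M_{n,t}(g,\cdot)\|_{\ell^2}\les L^3\|\tilde g(t)\|_{H^{-1}}$, which implies
\[
\|M_{n,t}\|_{\rm op}\les L^3R^{-3/2}=L^{-12},\qquad\|M_{n,t}\|_{\rm HS}\prec L^3 .
\]
There are $O(L^3)$ values of $n$. Therefore the norms of $\A^0$ for the splittings $g|hij$, $h|gij$, and $gj|hi$ are $\prec L^{-6}|I|$, and symmetrically for $\A^1$. All four norms of $\A-\A^0-\A^1$ are thus $\prec\tau|I|^{1/2}$. The chaos associated with $\A^0+\A^1$ is $\int_I\jb{B_0g,h}dt$ minus its mean, and this mean has norm $\les L^3L^{-24}|I|$. This proves \eqref{B2}.

Finally, $\|\Gamma(t)\|^2_{H^{1/2}\to L^2}$ is the norm of the matrix $\jb{\Gamma^*\varphi_n,\Gamma^*\varphi_{n'}}_{H^{-1/2}}$, of size $O(L^3)$. Each entry differs from its mean by $\prec\|M_{n,t}\|_{\rm op}\|M_{n',t}\|_{\rm HS}\prec L^{-9}$. As for the mean, for $f\in E_L$ we have
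\[
\E\|\Gamma^*f\|_{H^{-1/2}}^2\le\iint U(0,x,y)C_N(x,y)f(x)f(y)\,dx\,dy\les\log N\,\|f\|_{L^2}^2,
\]
because $|U(0)C_N|\les d_N^{-3}$. This gives \eqref{B3}.
\end{proof}

\section{Construction of the Gibbs measure}\label{SEC:4}

In this section, $N$ is any large real number, and $z,Y,\mathsf f$ are evaluated at $t=0$. The modes above $2N$ are Gaussian and independent of the others, so we usually regard $\rho_N$ as a measure on $E_{2N}^2$. We write $\phi=P_Nu$. The letter $\Xi$ stands for various random variables with $\Xi\prec1$.

\subsection{A representation of the truncated measure}
We use the variational method of Barashkov and Gubinelli \cite{BG1}, with the change of drift in the form used in \cite{OOT}.

\begin{proposition}\label{PROP:rep}
Let $\eps>0$, $N\ge N(\eps)$, and $r\ge N^\eps$. Let $\Omega_0$ be a set of paths $\vec Z$ of probability greater than $\frac12$. Then there is a compact set $\mathcal A$ with $\rho_N(\mathcal A^c)\le e^{-r^2/10}$, each element of which has the form
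\begin{equation}\label{rep}
\vec u=\vec Z_1-(\Upsilon,0)+\vec\theta,\qquad \vec Z\in\Omega_0,\quad\|\vec\theta\|_{\HH^1}\le r.
\end{equation}
\end{proposition}

\begin{proof}
By inner regularity we may assume that $\Omega_0$ is compact. Let $\mathcal A$ be the set of all points \eqref{rep}. The Bou\'e--Dupuis formula \cite{BD,Us} states that, for $F$ measurable, bounded below, and of polynomial growth,
\[
-\log\E e^{-F(\vec Z_1)}=\inf_{\vec\Theta}\E\Big[F(\vec Z_1+\vec\Theta_1)+\frac12\int_0^1\|\partial_\lambda\vec\Theta\|_{\HH^1}^2d\lambda\Big].
\]
The infimum runs over adapted paths of finite mean energy with $\vec\Theta_0=0$. We take $F=V_N(P_Nu)+F_0$, and write $\vec\Theta_\lambda=\vec\theta_\lambda-(\Upsilon_\lambda,0)$ and $\vartheta=P_N\theta_1$. Since $\wk{\zeta_\lambda^3}$ is a martingale,
\[
\E\int_0^1\jb{\partial_\lambda\theta,\partial_\lambda\Upsilon}_{H^1}d\lambda=\E\jb{\wk{z^3},\vartheta}.
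\]
Let $a_N$ be the value of the functional for $\vec\theta=0$ and $F_0=0$. In general, the functional equals
\[
a_N+\E\Big[F_0+\int_\M\Big(\mathsf f\vartheta+\tfrac12\NN'(z-Y)\vartheta^2+(z-Y)\vartheta^3+\tfrac14\vartheta^4\Big)+\frac12\int_0^1\|\partial_\lambda\vec\theta\|_{\HH^1}^2d\lambda\Big].
\]
By Proposition~\ref{PROP:obj}, \eqref{P1}, and \eqref{P2}, the first three terms of the integral over $\M$ are bounded in absolute value by
\[
\Xi\big(\|\theta_1\|_{H^1}+\|\theta_1\|_{H^1}\|\vartheta\|_{L^4}+\|\theta_1\|_{H^1}^{1/2}\|\vartheta\|_{L^4}^{5/2}\big)
\le\tfrac14\|\theta_1\|_{H^1}^2+\tfrac14\|\vartheta\|_{L^4}^4+C(1+\Xi)^8 .
\]
Take $F_0=r^2\mathbf 1_{\mathcal A}$. On $\Omega_0$ we have $F_0+\frac14\|\vec\theta_1\|_{\HH^1}^2\ge\frac14r^2$, so the infimum is at least $a_N+\frac18r^2-N^\eps$. Taking instead $F_0=0$ and $\vec\theta=0$ gives $-\log Z_N\le a_N$. Hence $\rho_N(\mathcal A^c)\le\int e^{-r^2\mathbf 1_{\mathcal A}}d\rho_N\le e^{-r^2/10}$.
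\end{proof}

This gives a \emph{transfer principle}. Suppose that, for some $k$ and all $\vec\theta$,
\[
|H(\vec Z_1-(\Upsilon,0)+\vec\theta)|\le b\,\Xi\,(1+\|\vec\theta\|_{\HH^1})^k .
\]
Then $H\prec b$ under $\rho_N$. To see this, take $\Omega_0=\{\Xi\le N^\eps\}$ and let $r$ vary.

\begin{corollary}\label{COR:mom}
Under $\rho_N$, we have
$\|\Pi_{2N}\vec u\|_{\HH^{-1/2}}+\|\NN'(\phi)\|_{\CC^{-1}}+\|P_N\NN(\phi)\|_{H^{-3/2}}\prec1$.
For every $s'<-\frac12$, the stationary solution of \eqref{NLWN} satisfies
\begin{equation}\label{stat}
\|\Pi_{2N}\vec u\|_{C^{1/4}([0,1];\HH^{-2})}+\|\vec u\|_{C([0,1];\HH^{s'})}\prec1.
\end{equation}
\end{corollary}

\begin{proof}
For the first claim, expand $\NN$ and $\NN'$ around $z-Y$, and use Proposition~\ref{PROP:obj}, \eqref{P1}--\eqref{P3}, and the transfer principle. The H\"older bound then follows from the equation and stationarity. With a net in time, it gives the last bound for the modes up to $2N$. The other modes form a stationary linear solution, whose norm in $C([0,1];\HH^{s'})$ has bounded moments.
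\end{proof}

\subsection{Variation of the cutoff}
Let $M\le N$, and let $n_N(q)$ be the Lebesgue density of $q=\Pi_Mu$ under $\rho_N$. Put $\dot\gamma=N\partial_N\gamma_N=18\int C_N^2\dot C\,dy$ and
\[
\RR_N(u)=\frac12\jb{\NN(\phi),\dot C\NN(\phi)}-\frac12\int_\M\dot\gamma\,\wk{\phi^2}\,dx .
\]
We differentiate in $N$ as in Polchinski's equation \cite{Po}. The covariance of $\phi$ under $\mu$ has derivative $\dot C$, which vanishes on $E_M$. Since $\partial_\sigma H_k=-\frac12H_k''$, we have
\[
\big(N\partial_N+\tfrac12\mathrm{Tr}(\dot C\nabla_\phi^2)\big)e^{-V_N}=\RR_Ne^{-V_N}.
\]
Gaussian integration by parts therefore gives, for fixed $M$,
\begin{equation}\label{flow}
N\partial_N\log n_N(q)=\E_{\rho_N}[\RR_N\,|\,q]-\E_{\rho_N}[\RR_N].
\end{equation}

\begin{proposition}\label{PROP:R}
Under $\rho_N$, we have $\|\nabla\RR_N\|_{H^{-1}}+|\RR_N-\E_{\rho_N}\RR_N|\prec N^{-1/2}$.
\end{proposition}

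\begin{proof}
The $L^2$-gradient is $\nabla\RR_N=P_N\big(\NN'(\phi)\dot C\NN(\phi)-\dot\gamma\phi\big)$. At a point \eqref{rep}, we have $\phi=z+w$ with $w=P_N\theta-Y$, and $\|w\|_{L^6}+\|w\|_{H^{1/2}}\le\Xi(1+\|\theta\|_{H^1})$. We claim that
\begin{equation}\label{gradR}
\|\nabla\RR_N\|_{H^{-1}}\le N^{-1/2}\,\Xi\,(1+\|\theta\|_{H^1})^5.
\end{equation}
Expand $\NN'(\phi)\dot C\NN(\phi)$ in powers of $w$. The operator $\dot C$ has norm $O(N^{-2})$ on $L^2$. So a term of total degree $k$ in $z$ is at most $N^{k/2-2}\,\Xi\,(1+\|w\|_{L^6})^5$ in $L^{6/5}\subset H^{-1}$. This is enough if $k\le3$. The remaining terms, together with $-\dot\gamma\phi$, add up to
\[
O_5+wO_4+9\wk{z^2}\big(\dot C(w\wk{z^2})-w\dot C\wk{z^2}\big),
\]
where
\[
O_5=3\wk{z^2}\dot C\wk{z^3}-\dot\gamma z,\qquad O_4=6z\dot C\wk{z^3}+9\wk{z^2}\dot C\wk{z^2}-\dot\gamma .
\]
By interpolation between $a=0$ and $a=1$,
\begin{equation}\label{diff}
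\iint N^3(1+Nd)^{-10}|w(x)-w(y)|^2dx\,dy\les N^{-2a}\|w\|_{H^a}^2,\qquad0\le a\le1.
\end{equation}
Hence the commutator term is at most $N^{-1/2}\,\Xi\,\|w\|_{H^{1/2}}$ in $L^2$.

Consider next the covariance of $O_4$ or $O_5$ at two points $x,x'$. The kernels $\dot C(x,y)$ and $\dot C(x',y')$ contribute $N^{-4}$, and they confine $y,y'$ to distance $O(N^{-1})$ from $x,x'$, with rapidly decaying tails. A contraction between $\{x,y\}$ and $\{x',y'\}$ thus contributes $d_N(x,x')^{-1}\le N$, and any other contraction contributes $N$.

By the choice of $\gamma_N$, $O_4$ is centered. So there is at least one contraction of the first kind, and the covariance is $\les N^{-1}d_N^{-1}$. This gives $\|O_4\|_{\CC^{-1/2}}\prec N^{-1/2}$, and \eqref{P1} handles $wO_4$.

The components of $O_5$ in the chaoses of order three and five have covariance $\les N^{-2}d_N^{-3}\le N^{-1}d_N^{-2}$. So they are $\prec N^{-1/2}$ in $H^{-1}$. The component of order one is $Dz$, where
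\[
Dh(x)=18\int(C_N^2\dot C)(x,y)\big(h(y)-h(x)\big)dy .
\]
The operator $D$ is symmetric, and $\|D\|_{H^1\to L^2}\les N^{-1}$ by \eqref{diff}. Thus $\|Dz\|_{H^{-1}}\les N^{-1}\|z\|_{L^2}\prec N^{-1/2}$. This proves \eqref{gradR}.

Now shift $\vec Z$ in a Cameron--Martin direction $\vec h$ of norm one. The derivative of $Z_1-\Upsilon$ is
\begin{equation}\label{Mall}
h_1-3\om^{-2}P_N\int_0^1\wk{\zeta_\lambda^2}P_Nh_\lambda\,d\lambda .
\end{equation}
By \eqref{P1} and \eqref{O1}, its $H^1$-norm is at most $\Xi$, uniformly in $\vec h$. The Gaussian Poincar\'e inequality and \eqref{gradR} give $\RR_N(Z_1-\Upsilon)-c_N\prec N^{-1/2}$ for a constant $c_N$. Adding $\theta$ changes $\RR_N$ by at most $N^{-1/2}\,\Xi\,(1+\|\theta\|_{H^1})^6$. The transfer principle concludes the proof.
\end{proof}

\subsection{Conditioning on the low frequencies}
From now on, $M=c_0\sqrt N$, and $K\in[N,2N]$ is a second cutoff parameter. Let $\mathcal U(u)=\frac12\|u\|_{H^1}^2+V_K(P_Ku)$. Since $\NN'\ge-CN$, we can fix $c_0$ so that
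\begin{equation}\label{convex}
\nabla^2\mathcal U(u)[h,h]\ge\tfrac12\|h\|_{H^1}^2\qquad\text{for all $u$ and all }h\perp E_M.
\end{equation}
Write $(q,v)=\Pi_M\vec u$. Under $\rho_K$, the variable $v$ is a standard Gaussian vector, independent of all other coordinates; we call its law $\mu'$. A bar denotes conditional expectation given $(q,v)$. We set
\[
\mathrm{Var}\,F=\ov{(F-\ov F)^2},\qquad j_F=\ov{(F-\ov F)\nabla_q\mathcal U}=\ov{(F-\ov F)\Pi_M\NN(\phi)}.
\]
Differentiation under the integral sign gives
\begin{equation}\label{cond}
\nabla_q\ov F=\ov{\nabla_qF}-j_F,\qquad\nabla\log n_K=-\ov{\nabla_q\mathcal U}.
\end{equation}

\begin{lemma}\label{LEM:BL}
Let $\|dF\|_\perp$ be the norm of the differential of $F$ on $\Pi_M^\perp\HH^1$. Then
\[
\mathrm{Var}\,F\le2\,\ov{\|dF\|_\perp^2},\qquad\|j_F\|_{L^2}\le b(q)(\mathrm{Var}\,F)^{1/2},
\]
where $b$ does not depend on $F$, and $b\prec1$ under $\rho_K$.
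\end{lemma}

\begin{proof}
The first bound is the Brascamp--Lieb variance inequality \cite{BL}, which applies by \eqref{convex}. We apply it to $F'=\jb{\NN(\phi),g}$ with $g\in E_M$. For $h\perp E_M$, we have $\|g\|_{H^1}\|h\|_{L^2}\le\|g\|_{L^2}\|h\|_{H^1}$. So \eqref{P1} gives $\|dF'\|_\perp\prec\|\NN'(\phi)\|_{\CC^{-1}}\|g\|_{L^2}$. The second bound now follows from the Cauchy--Schwarz inequality and Corollary~\ref{COR:mom}.
\end{proof}

\begin{lemma}\label{LEM:m}
The locally Lipschitz function $m=\min_{N\le K\le2N}n_K$ satisfies
\[
1-\int m\,dq\prec N^{-1/2},\qquad\int\big\|\nabla\log(n_K/m)\big\|_{H^{-1/2}}\,m\,dq\prec N^{-1/4}\quad(N\le K\le 2N).
\]
\end{lemma}

\begin{proof}
We have $n_N-m\le\int_N^{2N}|\partial_Kn_K|dK$, so \eqref{flow} and Proposition~\ref{PROP:R} give the first bound. At almost every $q$, $\nabla\log m$ equals $\nabla\log n_{K'}$ for a minimizing $K'$. By \eqref{flow} and the definition of $m$, the second integral is therefore at most
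\[
\int_N^{2N}\E_{\rho_K}\|\nabla_q\ov{\RR_K}\|_{H^{-1/2}}\frac{dK}K .
\]
By \eqref{cond} and Lemma~\ref{LEM:BL}, the norm here is at most $(M^{1/2}+2b)\big(\ov{\|\nabla\RR_K\|_{H^{-1}}^2}\big)^{1/2}$. This is $\prec N^{-1/4}$.
\end{proof}

We define a sub-probability measure $\pi_N$ on pairs of data as follows. Choose $(q,v)$ according to $m(q)dq\,d\mu'(v)$. Then complete it in two conditionally independent ways, according to $\rho_N$ and $\rho_{2N}$. The marginals of $\pi_N$ are dominated by $\rho_N$ and $\rho_{2N}$, so there is a coupling of these two measures which dominates $\pi_N$. We glue these couplings into a Markov chain $(\vec u_{0,N})$, indexed by large dyadic $N$ and independent of $\xi$.

\subsection{Proof of Theorem~\ref{THM:1}}
By Lemma~\ref{LEM:m} and the Borel--Cantelli lemma, almost surely $\Pi_M\vec u_{0,N}=\Pi_M\vec u_{0,2N}$ for all large $N$. Take $s<s'<-\frac12$. By \eqref{stat}, the modes above $M$ are $\prec M^{s-s'}$ in $\HH^s$. Hence $\vec u_{0,N}$ converges almost surely in $\HH^s$ to some $\vec u_0$, and
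\begin{equation}\label{agree}
\Pi_M\vec u_{0,N}=\Pi_M\vec u_0\quad\text{for all large }N.
\end{equation}
Let $\rho$ be the law of $\vec u_0$. To get the total variation bound, apply \eqref{flow} to the modes in $E_N$ and integrate the cutoff parameter from $N$ to $\infty$.

For the singularity, we use the test function of \cite{BG2}, namely $H(u)=\int H_4(P_{N/2}u;\sigma_{N/2})dx$. It depends only on $\Pi_Nu$. Under $\mu$, it is centered with variance $O(N)$. At a point \eqref{rep}, write $P_{N/2}u=z'+w$, with $z'=P_{N/2}Z_1$ and $w=P_{N/2}(\theta-Y)$. Note that $\|Y\|_{H^1}+\|P_{N/2}\wk{z'^3}\|_{H^{-1}}\prec N^{1/2}$. By Proposition~\ref{PROP:obj} and \eqref{P1},
\[
\big|H+4\jb{\wk{z'^3},P_{N/2}\Upsilon}\big|\le N^{1/2}\,\Xi\,(1+\|\theta\|_{H^1})^4 .
\]
The pairing has variance $\prec N$, by the Poincar\'e inequality, \eqref{Mall}, and \eqref{P1}. Its mean is $\frac32\iint G^4$, where $G$ is the kernel of $\om^{-2}P_{N/2}$. The local Weyl law gives $G(x,x)\gtrsim N$, and $|\nabla G|\les N^2$. So the mean is $\gtrsim N$. By the transfer principle and the total variation bound, $\rho(H<-N^{3/4})\to1$, while $\mu(H<-N^{3/4})\to0$. \qed

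\begin{remark}\label{REM:const}
The only properties of $\gamma_N$ used in this paper are $|\gamma_N|\les\log N$ and $\dot\gamma=18\int C_N^2\dot C\,dy+O(N^{-1})$. By \eqref{K2}, $\dot C=\alpha Nk(Nd)+O(N^{-1})$ for a Schwartz profile $k$ determined by $\chi$. Hence $C_N=\alpha\int_0^Nk(Kd)dK+O(1)$. It follows that $3N\partial_N\sigma_N=aN+O(N^{-1})$ and $\dot\gamma=a'+O(N^{-1})$, with $a,a'$ independent of $\M$. The convergence and invariance statements therefore also hold for the nonlinearity $\phi^3-(aN-a'\log N)\phi$.
\end{remark}

\section{Local theory for the linearized flow}\label{SEC:5}

\subsection{Reduction to low frequencies}
Let $u$ solve \eqref{NLWN} on $E_{2N}$, and put $\phi=P_Nu$ and $V=\NN'(\phi)$. Let $J_N(t,t_0)$ be the solution operator on $X$, from time $t_0$ to time $t$, of
\begin{equation}\label{lin}
\dt^2w\pm\nu\dt w+\om^2w+P_N(VP_Nw)=0,\qquad\pm=\mathrm{sgn}(t-t_0).
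\end{equation}
Let $G_N(t,t_0)f$ be the first component of $J_N(t,t_0)(0,f)$. We define
\begin{align*}
\Lambda_N(T)&=\sup_{t,t_0\in[0,T]}\|J_N(t,t_0)\|_{X\to X},\\
\lambda_N(T,K)&=\sup_{t,t_0\in[0,T]}\|\Pi_KG_N(t,t_0)\Pi_K\|_{L^2\to L^2}\le\Lambda_N(T).
\end{align*}
If $w$ and $w'$ solve \eqref{lin} with the signs $+$ and $-$ respectively, then
\begin{equation}\label{symp}
\jb{w,\dt w'}-\jb{\dt w,w'}-\nu\jb{w,w'}\quad\text{is constant in time.}
\end{equation}
In particular, $G_N(t_0,t)=-G_N(t,t_0)^*$.

\begin{proposition}\label{PROP:good}
Let $0<\eps<1$. There are $p<2$ and $T_1>0$ such that, for large $N$, the closed set $\GG_N$ of pairs $(\vec u_0,\xi)$ with the following properties has $\rho_N\otimes\PP$-measure at least $1-N^{-1}$. Here $I\subset[0,T_1]$ is any interval.
\begin{itemize}
\item[(a)] $\|V\|_{\LL(I)}\le\frac18$ if $|I|\le N^{-\eps}$.
\item[(b)] $\|P_N(\phi w_1w_2)\|_{\YY(I)}\le N^\eps\|w_1\|_{\St(I)}\|w_2\|_{\St(I)}$ for $w_1,w_2$ with values in $E_{2N}$.
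\item[(c)] $\|\vec u\|_{C^{1/4}([0,T_1];\HH^{-2})}\le N^\eps$.
\item[(d)] $\Lambda_N(T)\le N^\eps\big(1+\lambda_N(T,N^\eps)\big)$ for all $T\le T_1$.
\end{itemize}
\end{proposition}

\begin{proof}
Property (c) follows from \eqref{stat}. We use \eqref{par} with $\kappa=\eps/200$, and we put $\beta=\tau^{-1/200}$. Constants and logarithms will be absorbed by one factor of $\beta$.

\smallskip\noindent\emph{Step 1: the solution on $[0,\tau]$.}
The left-hand sides of \eqref{O3}, \eqref{B1}, and \eqref{B2} are also $\prec N^C|I|$. If $p$ is close enough to $2$, we may thus replace $|I|^{1/2}$ by $|I|^{1/p}$ in these estimates, at the cost of a factor $\beta^{1/2}$. With probability at least $1-N^{-4}$, all the bounds in Propositions~\ref{PROP:obj} and~\ref{PROP:op} then hold in this form with constant $\beta$.

Outside a set of noises of probability $2N^{-4}$, this event has conditional probability greater than $\frac12$ given $\xi$. We apply Proposition~\ref{PROP:rep} with $r=\beta$. Outside a set of pairs $(\vec u_0,\xi)$ of measure $N^{-3}$, we obtain $u=\Psi-\widetilde Y+w$, where the stochastic objects obey the above bounds, $\vec w(0)=\vec\theta$, $\|\vec\theta\|_{\HH^1}\le\beta$, and
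\[
(\dt^2+\nu\dt+\om^2)w=-P_N\big(\mathsf f+\NN'(z-Y)P_Nw+3(z-Y)(P_Nw)^2+(P_Nw)^3\big).
\]
Let $\theta(t)$ be the first component of $S(t)\vec\theta$. By Sobolev's inequality, $\|P_N\theta\|_{L^4([0,\tau]\times\M)}\les\beta\tau^{1/4}$. Put $\delta(t)=\|\vec w-S(\cdot)\vec\theta\|_{\XX([0,t])}$. We apply Lemma~\ref{LEM:X}, using (iii) for the term $\wk{z^2}P_Nw$, \eqref{P1} for the rest of $\NN'(z-Y)P_Nw$, and (ii) for the quadratic term. As long as $t\le\tau$ and $\delta(t)\le1$, we get
\[
\delta(t)\le\beta^4\tau^{1/2}+C\big(\beta\tau^{1/4}+\delta(t)\big)^3 .
\]
By continuity, $\delta(\tau)\le2\beta^4\tau^{1/2}$. Now write
\[
\phi=z+y+y',\qquad y=\Pi_L\theta(t)-Y,\qquad y'=P_N(w-\Pi_L\theta(t)).
\]
Since $\|\Pi_L^\perp\vec\theta\|_X\le\beta\tau$, we have $\|y'\|_{\St([0,\tau])}\les\beta^4\tau^{1/2}$. Also $\|y\|_{L^\infty L^4}\les\beta$ and $\|\Pi_L\theta(t)\|_{\CC^1}\les\beta L^{3/2}$.

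\smallskip\noindent\emph{Step 2: the potential on $[0,T_1]$.}
Let $T_1\le\frac14$. By stationarity, outside a set of measure $N^{-2}$, Step 1 applies on every interval $[j\tau,(j+1)\tau]$ which meets $[0,T_1]$. We define $z,y,y',B_0$ piecewise. Then $\|y'\|_{\St([0,T_1])}\le\beta^5\tau^{1/4}$, and (b) follows from Lemma~\ref{LEM:X}. Decompose
\[
V=3\wk{z^2}+V_1+V_2,\qquad V_1=6zy+3y^2+\gamma_N,\qquad V_2=6(z+y)y'+3y'^2 .
\]
We have $\|V_1\|_{L^\infty\CC^{-1/2}}\les\beta^2\tau^{-3}$. By \eqref{P1} and Lemma~\ref{LEM:X},
\[
\|V_1\|_{\LL(I)}\le\tau^{-4}|I|,\qquad\|V_2\|_{\LL(I)}\le\beta^7\tau^{1/4},
\]
and $\|3\wk{z^2}\|_{\LL(I)}\le\beta^2|I|^{1/2}$ if $|I|\le\tau$. This proves (a), as well as $\|V\|_{\LL([0,T_1])}\le\tau^{-5}$.

Between frequencies above $R$, \eqref{P1} gains a factor $R^{-1/2}=\tau^{10}$ for $V_1$. By \eqref{B2}, the operator $\Pi_R^\perp B\Pi_R^\perp-B_0$ has norm $\les\beta\tau^{3/2}$ from $\XX$ to $\YY$ on each of the $O(\tau^{-1})$ intervals. Therefore, on any $I\subset[0,T_1]$,
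\begin{equation}\label{hh}
\big\|\Pi_R^\perp P_N(VP_N\Pi_R^\perp w)-3B_0w\big\|_{\YY}\le\tau^{1/5}\|\vec w\|_{\XX}.
\end{equation}

\smallskip\noindent\emph{Step 3: proof of \textup{(d)}.}
The operator $B_0$ is not small. However, by \eqref{B3} it is only logarithmically large, which is enough for a short time, as in Yudovich's argument \cite{Yu}. Indeed, if $(\dt^2\pm\nu\dt+\om^2+3B_0)w=f$, then Gronwall's inequality for $S(-t)\vec w$ gives
\[
\|\vec w\|_{\XX}\les N^{3C_0T_1}\log N\,\big(\|\vec w(t_0)\|_X+\|f\|_{\YY}\big).
\]
We fix $T_1$ so small that the total constant is at most $\tau^{-1/10}$ for large $N$.

Let $w$ solve \eqref{lin} on an interval $I\subset[0,T]$ with endpoint $t_0$. Put $w_\ell=\Pi_Rw$ and $a=\|w_\ell\|_{L^\infty(I;L^2)}$. Apply the last estimate to $\Pi_R^\perp w$ and absorb the error \eqref{hh}. This gives
\[
\|\Pi_R^\perp\vec w\|_{\XX}\le2\tau^{-1/10}\big(\|\vec w(t_0)\|_X+\tau^{-5}\|(w_\ell,0)\|_{\XX}\big).
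\]
The path $S(-t)(w_\ell,0)$ is bounded in $X$ by $R^{1/2}a$, and its Lipschitz constant is $\les R\|\vec w\|_{\XX}$. Since $p\ge\frac32$, we get $\|(w_\ell,0)\|_{\XX}\les Ra^{1/3}\|\vec w\|_{\XX}^{2/3}$. Returning to \eqref{lin}, we find
\[
\|\vec w\|_{\XX}\les\|\vec w(t_0)\|_X+\tau^{-5}\big(\|\Pi_R^\perp\vec w\|_{\XX}+\|(w_\ell,0)\|_{\XX}\big)\les\tau^{-31}\big(\|\vec w(t_0)\|_X+a^{1/3}\|\vec w\|_{\XX}^{2/3}\big),
\]
and so
\begin{equation}\label{apriori}
\|\vec w\|_{\XX}\les\tau^{-93}\big(\|\vec w(t_0)\|_X+\|\Pi_Rw\|_{L^\infty L^2}\big).
\end{equation}
To bound the last term, let $t\in I$ and $g\in E_R$ with $\|g\|_{L^2}=1$. Apply \eqref{apriori} to $\vec w'=J_N(\cdot,t)(0,g)$ between $t$ and $t_0$. We obtain $\|\vec w'(t_0)\|_X\les\tau^{-93}(1+\lambda_N(T,R))$. By \eqref{symp}, $|\jb{w(t),g}|\le2\|\vec w(t_0)\|_X\|\vec w'(t_0)\|_X$. Inserting this in \eqref{apriori} gives $\Lambda_N(T)\les\tau^{-186}(1+\lambda_N(T,R))$. Since $R\le N^\eps=\tau^{-200}$, (d) follows.
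\end{proof}

\subsection{Nonlinear stability}
For the rest of the paper, $\eta=10^{-5}$, and we apply Proposition~\ref{PROP:good} with $\eps=\eta/4$. For $T\le T_1$, let
\[
\GG_N(T)=\GG_N\cap\{\Lambda_N(T)\le N^\eta\}.
\]

To treat both values of $\nu$ at once, we include the noise in the state, as in the heat bath description of Langevin dynamics \cite{FKM}. An \emph{extended state} is a pair $\uu=(\vec u,\xi)$, where $\vec u\in E_{2N}^2$ and $\xi=\dt W$ for a continuous path $W:[0,T_1]\to E_{2N}$. For $t_0\le t$, we define $\Theta^N_{t,t_0}\uu$ in two steps. First, solve \eqref{NLWN} on $[t_0,t]$ with data $\vec u$, and replace $\vec u$ by $\vec u(t)$. Second, replace $\xi$ by $\xi-\sqrt{2\nu}\,\dt u$ on $[t_0,t]$. The inverse map $\Theta^N_{t_0,t}$ is obtained by solving the equation backward, with $-\nu\dt u$ in place of $\nu\dt u$. We have $\Theta^N_{t_2,t_1}\Theta^N_{t_1,t_0}=\Theta^N_{t_2,t_0}$ for all times.

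These maps preserve $\rho_N\otimes\PP$. For $\nu=0$ this is clear. For $\nu=1$, the stationary Langevin process $u(t)$ has the same law as $u(-t)$, and the noise which drives the latter is $(\xi-\sqrt{2}\,\dt u)(-t)$. Hence the modified noise is white and independent of $\vec u(t)$.

Distances, derivatives, and Lipschitz constants on extended states refer to the norm
\[
\|(\vec w,f)\|^2=\|\vec w\|_X^2+\|f\|_{L^2([0,T_1];H^{-1/2})}^2,
\]
which may be infinite. Closed balls are compact in the uniform topology of $(\vec u,W)$, so the distance to a closed set is a Borel function.

\begin{lemma}\label{LEM:stab}
Let $\uu\in\GG_N(T)$ and $t,t_0\in[0,T]$. On the ball of radius $N^{-7\eta}$ around $\Theta^N_{t_0,0}\uu$, the first two derivatives of $\Theta^N_{t,t_0}$ are bounded by $N^{7\eta}$.
\end{lemma}

\begin{proof}
Consider \eqref{lin} with a forcing term $f$. On an interval of length at most $N^{-\eps}$, property (a) gives
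\begin{equation}\label{short}
\|\vec w\|_{\XX}\le2\|\vec w(t_0)\|_X+4\|f\|_{\YY}.
\end{equation}
Split the interval between $t_0$ and $t$ into $O(N^\eps)$ such pieces, and split $f$ accordingly. Since $\Lambda_N(T)\le N^\eta$, \eqref{short} holds on the whole interval with constants $O(N^{2\eps+\eta})$.

Now perturb the extended state at time $t_0$ by $(\vec h,f)$. The difference $w$ of the two solutions satisfies \eqref{lin} with data $\vec h$ and forcing
\[
\sqrt{2\nu}f-P_N\big(3\phi(P_Nw)^2+(P_Nw)^3\big).
\]
By (b) and Lemma~\ref{LEM:X}, this is an equation $\vec w=\mathsf L_1(\vec h,f)+\mathsf L_2(\vec w,\vec w)+\mathsf L_3(\vec w,\vec w,\vec w)$ in $\XX$, with multilinear maps of norm at most $N^{2\eta}$. For $\|(\vec h,f)\|\le N^{-7\eta}$, the contraction principle gives a smooth solution map, whose first two derivatives are $O(N^{2\eta})$ and $O(N^{6\eta})$. The resulting perturbation of the extended state is $\vec w(t)$ in the first component. In the second, it is $f$, with $\mp\sqrt{2\nu}\,\dt w$ added between $t_0$ and $t$. The lemma follows.
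\end{proof}

\section{Global well-posedness and invariance}\label{SEC:6}

\subsection{A commutator estimate for the Liouville equation}
We extend $\pi_N$ to pairs $(\uu,\uu')$ of extended states, at the levels $N$ and $2N$, in two ways. Under $\boldsymbol\pi_N$, the two white noises agree on $E_M$ and are independent above $M$. Under $\boldsymbol\pi'_N$, they are projections of the same white noise. In both cases they are independent of the data.

Let $F$ be $\Lambda$-Lipschitz, and let $F^\flat$ be its conditional expectation given $\Pi_M\uu$. Above the frequency $M$, our norm is at most $M^{-1/2}$ times the Cameron--Martin norm. Hence Lemma~\ref{LEM:BL} and the Gaussian Poincar\'e inequality give
\begin{equation}\label{conc}
\|F-F^\flat\|_{L^2(\rho_N\otimes\PP)}\les N^{-1/4}\Lambda,
\end{equation}
and likewise at the level $2N$. So, if $F$ and $G$ are $\Lambda$-Lipschitz and bounded by $1$,
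\begin{equation}\label{same}
\Big|\int F(\uu)G(\uu')\,d(\boldsymbol\pi_N-\boldsymbol\pi_N')\Big|\les N^{-1/4}\Lambda .
\end{equation}

The next proposition says that $\boldsymbol\pi_N$ is almost invariant under the pair of flows.

\begin{proposition}\label{PROP:comm}
Let $F_r=F\circ\Theta^N_{t_0,r}$ and $G_r=G\circ\Theta^{2N}_{t_0,r}$ for $r\in[t_0,t]\subset[0,T_1]$. Assume that all these functions are Borel, bounded by $1$, and $\Lambda$-Lipschitz with $\Lambda\ge1$, and that they vanish for $\vec u$ outside a bounded set. Then $\mathcal I(r)=\int F_r(\uu)G_r(\uu')d\boldsymbol\pi_N$ satisfies
\[
|\mathcal I(t)-\mathcal I(t_0)|\prec N^{-1/4}\Lambda^2|t-t_0| .
\]
\end{proposition}

\begin{proof}
\emph{The case $\nu=0$.} We may freeze the two noises. Then
\[
\mathcal I=\int\ov{F_r}\,\ov{G_r}\,m\,dq\,d\mu'(v),
\]
where the bars refer to $\rho_N$ and $\rho_{2N}$ respectively. We drop the index $r$. Almost everywhere, $\partial_rF$ is minus the derivative of $F$ along the Hamiltonian vector field. The part of this derivative which involves the modes above $M$ has conditional expectation zero, by integration by parts. Hence, by \eqref{cond},
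\begin{align*}
-\partial_r\ov F&=v\cdot\ov{\nabla_qF}-\mathrm{div}_v\,\ov{F\nabla_q\mathcal U}\\
&=v\cdot\nabla_q\ov F+\nabla\log n_N\cdot\nabla_v\ov F+(v\cdot j_F-\mathrm{div}_vj_F).
\end{align*}
The same identity holds for $G$, with $n_{2N}$. The vector field $v\cdot\nabla_q+\nabla\log m\cdot\nabla_v$ is divergence free for $m\,dq\,d\mu'$, so applying it to $\ov F\,\ov G$ gives integral zero. We subtract this integral, and integrate by parts in $v$ in the terms containing $j$. The result is
\[
-\mathcal I'=\int\Big(\ov G\,\nabla\log\frac{n_N}m\cdot\nabla_v\ov F+\ov F\,\nabla\log\frac{n_{2N}}m\cdot\nabla_v\ov G+j_F\cdot\nabla_v\ov G+j_G\cdot\nabla_v\ov F\Big)m\,dq\,d\mu' .
\]
The conditional laws do not depend on $v$. So $\nabla_v\ov F$ and $\nabla_v\ov G$ are bounded by $\Lambda$ in $H^{1/2}$, and Lemma~\ref{LEM:m} bounds the first two terms by $\prec N^{-1/4}\Lambda$. By Lemma~\ref{LEM:BL}, $\|j_F\|_{L^2}\les b(q)M^{-1/2}\Lambda$, and similarly for $j_G$. Since $m\le\min(n_N,n_{2N})$, the last two terms are $\prec N^{-1/4}\Lambda^2$.

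\emph{The case $\nu=1$.} We use a splitting with time step $\delta\to0$, at fixed $N$. Let $\Theta^0$ be the Hamiltonian flow for time $\delta$, acting on $\vec u$ only. Let $\mathcal O$ be the following map on extended states. It fixes $u$, it evolves the velocity $u^1$ by $\dt u^1=-u^1+\sqrt2\xi$ on $[r,r+\delta]$, and it replaces $\xi$ by $\xi-\sqrt2u^1$ on this interval. By time reversal, $\mathcal O$ preserves the Gaussian law of the velocity and the noise, mode by mode. Hence $\mathcal O\times\mathcal O$ preserves $\boldsymbol\pi_N$.

On $[r,r+\delta]$, the true velocity differs from $u^1$ by $-\int_r^{\cdot}\nabla\mathcal U\,dt'+O(\delta^2)$, and both vary by $O(\delta^{1/2})$. It follows that
\[
\int\big\|\Theta^N_{r+\delta,r}\uu-\Theta^0\mathcal O\uu\big\|\,d(\rho_N\otimes\PP)\le c(N)\,\delta^{3/2}.
\]
Here all error terms have finite moments, since each of the three evolutions preserves $\rho_N$. The same holds at the level $2N$. Therefore
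\[
\mathcal I(r)=\int(F_{r+\delta}\circ\Theta^0)(G_{r+\delta}\circ\Theta^0)\,d\boldsymbol\pi_N+O\big(c(N)\Lambda\delta^{3/2}\big).
\]
Because the supports are bounded in $\vec u$, composition with the Hamiltonian flow for times up to $\delta$ at most doubles the Lipschitz constants when $\delta$ is small. By the first case, the last integral differs from $\mathcal I(r+\delta)$ by $\prec N^{-1/4}\Lambda^2\delta$. We sum over the steps and let $\delta\to0$.
\end{proof}

\subsection{Comparison of consecutive truncations}
Let $(\vec u_{0,N})$ be the chain of Section~\ref{SEC:4}. Put $\uu_N=\Pi_{2N}(\vec u_{0,N},\xi)$ and $\vec u_N(t)=\Phi_N(t)(\vec u_{0,N},\xi)$.

\begin{proposition}\label{PROP:comp}
Let $T\le T_1$ and let $N$ be large. Outside an event of probability $N^{-1/20}$, the conditions $\uu_N\in\GG_N(T)$ and $\uu_{2N}\in\GG_{2N}(T)$ imply
\begin{gather}
\sup_{t\le T}\|\Pi_{N^\eta}(\vec u_N-\vec u_{2N})(t)\|_{\HH^{1/2}}\le N^{-\eta},\label{C1}\\
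|\lambda_N(T,K)-\lambda_{2N}(T,K)|\le1\qquad\text{for all }K\le N^\eta.\label{C2}
\end{gather}
\end{proposition}

\begin{proof}
Let $A=N^{8\eta}$, so that Lemma~\ref{LEM:stab} holds at both levels with radius $A^{-1}$ and bound $A$. We compare the two flows after a small kick in the velocity. Fix $0\le t_0\le t\le T$. Let $\vec h$ be $0$ or $(0,A^{-4}\varphi_n)$ with $\om_n\le N^\eta$, and view it as a shift of the extended state. Let $\ell$ be a coordinate of $\Pi_{N^\eta}\vec u$ in the normalized eigenbasis of $\HH^{1/2}$. Define
\[
f=\max\big(-1,\min(1,A^{-1}\ell)\big),\qquad\psi=\big(1-A^4\,\mathrm{dist}(\cdot,\GG_N(T))\big)_+ .
\]
The kicked flow is $\Theta_r=\Theta^N_{r,0}$ before $t_0$, and $\Theta_r=\Theta^N_{r,t_0}(\Theta^N_{t_0,0}+\vec h)$ from $t_0$ on. Put
\[
\psi_r=\psi\circ\Theta_r^{-1},\qquad f_r=f\circ\Theta_t\circ\Theta_r^{-1}.
\]
Define $\psi'_r$ and $f'_r$ in the same way at the level $2N$, as functions of $\uu'$.

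By Lemma~\ref{LEM:stab}, a kicked trajectory which starts in $\{\psi>0\}$ stays within $2A^{-2}$ of an unkicked trajectory which starts in $\GG_N(T)$. Along it, all the maps $\Theta_{r'}\circ\Theta_r^{-1}$ have derivative at most $A^2$. Thus $\psi_rf_r^k$, $k=0,1,2$, is continuous along segments and locally $2A^6$-Lipschitz on $\{\psi_r>0\}$, and it vanishes elsewhere. So it is globally $2A^6$-Lipschitz. Its support is bounded in $\vec u$ by (c). Consider
\[
\mathcal D(r)=\int\psi_r\psi'_r\,(f_r-f'_r)^2d\boldsymbol\pi_N .
\]
We have $\mathcal D(t)=0$, because the two states agree on $E_M$. Expanding the square and using Proposition~\ref{PROP:comm}, we see that $\mathcal D$ varies by $\prec N^{-1/4}A^{12}$ on each side of the kick. The kick translates the common Gaussian vector $v$ by at most $A^{-4}$. The density of this translation has $L^2$-norm at most $2$, and the integrand lies in $[0,4]$. So the values of $\mathcal D$ before and after the kick satisfy $\mathcal D(t_0-)\le4\mathcal D(t_0)^{1/2}$. With \eqref{same}, we conclude that
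\[
\int\psi\psi'\,\big(f\circ\Theta_t-f\circ\Theta_t'\big)^2d\boldsymbol\pi'_N\le N^{-1/9},
\]
where $\Theta'_t$ is the kicked flow at the level $2N$.

On $\GG_N(T)\times\GG_{2N}(T)$ we have $\psi\psi'=1$, and the truncation in $f$ is inactive by (c). By Chebyshev's inequality, outside a set of measure $N^{-1/18}$, the values of $\ell$ on the two kicked solutions at time $t$ differ by at most $AN^{-1/36}$. We take a union over all $\ell$ and $\vec h$, and over $t_0,t$ in a grid of mesh $A^{-3}$. There are at most $A^7$ choices. We also discard the part of the coupling not accounted for by $\pi_N$. The total probability removed is at most $N^{-1/20}$. On the remaining event, the kicked solutions at grid times differ by at most $A^{-7}$ in $\Pi_{N^\eta}\HH^{1/2}$.

The case $\vec h=0$ and the H\"older bound (c) give \eqref{C1}. Next, subtract the case $\vec h=0$ from the case $\vec h=(0,A^{-4}\varphi_n)$, and use Taylor's formula with Lemma~\ref{LEM:stab}. At grid times $t_0\le t$, we get
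\[
\big\|\Pi_{N^\eta}(G_N-G_{2N})(t,t_0)\varphi_n\big\|_{L^2}\les A^{-3}.
\]
There are $O(N^{3\eta})$ values of $n$. Moreover, $\|\dt\Pi_{N^\eta}G_N\|_{L^2\to L^2}\le N^{\eta/2}\Lambda_N(T)$ and $G_N(t_0,t)=-G_N(t,t_0)^*$, and likewise for $G_{2N}$. Hence $\|\Pi_{N^\eta}(G_N-G_{2N})\Pi_{N^\eta}\|\le1$ on all of $[0,T]^2$. This gives \eqref{C2}.
\end{proof}

\subsection{Induction on scales}

\begin{proposition}\label{PROP:loc}
For every $\delta>0$, there are $T_0\in(0,1]$, an event $\Sigma$ with $\PP(\Sigma^c)\le\delta T_0$, and a Borel map $\Phi^\delta$, such that $\vec u_N\to\Phi^\delta(\vec u_0,\xi)$ in $C([0,T_0];\HH^s)$ almost surely on $\Sigma$.
\end{proposition}

\begin{proof}
Take a large dyadic $N_0$, and put $T_0=N_0^{-2\eps}$. For each $N$, divide $[0,T_0]$ into $\lceil N^\eps\rceil$ equal steps. Let $\Sigma$ be the event on which the following hold for all dyadic $N\ge N_0$. First, $\uu_N\in\GG_N$. Second, the implication in Proposition~\ref{PROP:comp} is valid for every $T$ in the subdivision attached to $2N$. Then
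\[
\PP(\Sigma^c)\les N_0^{\eps-1/20},
\]
which is at most $\delta T_0$ for $N_0$ large.

We claim that $\Lambda_N(T_0)\le N^\eta$ on $\Sigma$ for all $N\ge N_0$. If $N\le N_0^2$, then $T_0\le N^{-\eps}$, and \eqref{short} gives $\Lambda_N(T_0)\le2$. Let $N>N_0^2$, and assume the claim at all smaller scales. Let $N_1$ be the dyadic integer in $[\sqrt N,2\sqrt N)$, so that $N_1\ge N_0$ and $N_1^\eta\ge N^\eps$. Suppose that $\Lambda_N(T)\le N^\eta$ at a point $T$ of the subdivision attached to $N$; this is true for $T=0$. We apply \eqref{C2} with $K=N^\eps$, at time $T$ to the pair $(N/2,N)$ and at time $T_0$ to all earlier pairs down to $(N_1,2N_1)$. This gives
\[
\lambda_N(T,N^\eps)\le\lambda_{N_1}(T_0,N^\eps)+\log_2N\le N_1^\eta+\log_2N\les N^{\eta/2}.
\]
By property (d), $\Lambda_N(T)\les N^{3\eta/4}$. By \eqref{short}, $\Lambda_N$ at most doubles in one step, so it is still at most $N^\eta$ at the next point of the subdivision. The claim follows.

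Consequently, \eqref{C1} holds on $\Sigma$ with $T=T_0$ for all $N\ge N_0$. By \eqref{stat}, the modes of $\vec u_N$ and $\vec u_{2N}$ above $N^\eta$ are $\prec N^{\eta(s-s')}$ in $C([0,1];\HH^s)$. Hence $\vec u_N$ converges in $C([0,T_0];\HH^s)$ almost surely on $\Sigma$.

It remains to show that the limit depends on the chain only through $\vec u_0$. Fix $t\le T_0$ and a coordinate $\ell$. Let $F=\psi\cdot(f\circ\Theta^N_{t,0})$, with $\psi$ and $f$ as in the previous proof and $T=T_0$. On $\Sigma$ we have $\ell(\vec u_N(t))=AF(\uu_N)$ for large $N$. By \eqref{conc}, $A(F-F^\flat)(\uu_N)\to0$ in probability. By \eqref{agree}, $F^\flat(\uu_N)=F^\flat(\Pi_M\vec u_0,\Pi_M\xi)$ for large $N$. So $\lim\ell(\vec u_N(t))$ agrees almost surely on $\Sigma$ with a Borel function of $(\vec u_0,\xi)$. Countably many pairs $(t,\ell)$ determine the limit, and the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:2}}
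As in Bourgain's argument \cite{Bo}, the point is that the exceptional probability in Proposition~\ref{PROP:loc} is small compared with $T_0$. Let $\mathbf P_N$ be the law of $(\vec u_N,W)$ on $C(\R_+;\HH^s\times H^{-2})$. It is invariant under time shifts, which act on $W$ through its increments.

Fix $T$ and $\delta$. By Proposition~\ref{PROP:loc}, there is a compact subset of $C([0,T_0];\HH^s)$ which contains $\vec u_N$ with probability at least $1-2\delta T_0$, for every $N$. We apply this on the intervals $[jT_0,(j+1)T_0]$ which cover $[0,T]$. We obtain a compact subset of $C([0,T];\HH^s)$ of probability at least $1-2\delta(T+1)$. Hence $(\mathbf P_N)$ is tight.

Let $\mathbf P$ be a limit point. It is shift invariant, and $(\vec u(0),\xi)$ has law $\rho\otimes\PP$ under $\mathbf P$. The law of $(\vec u|_{[0,T_0]},\xi)$ under $\mathbf P$ dominates the law of $(\Phi^\delta(\vec u_0,\xi),\xi)$ restricted to $\Sigma$. So
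\[
\mathbf P\big(\vec u|_{[0,T_0]}=\Phi^\delta(\vec u(0),\xi)\big)\ge1-\delta T_0 .
\]
By shift invariance, with probability at least $1-\delta(T+1)$, the path $\vec u|_{[0,T]}$ is obtained from $(\vec u(0),\xi)$ by iterating $\Phi^\delta$. This rule does not depend on $\mathbf P$.

Now take two limit points, possibly equal, and couple them to be conditionally independent given $(\vec u(0),\xi)$. The two paths agree on $[0,T]$ with probability at least $1-2\delta(T+1)$. Since $\delta$ and $T$ are arbitrary, they agree almost surely. Thus $\mathbf P$ is unique, and $\vec u=\Phi(\cdot)(\vec u(0),\xi)$ almost surely under $\mathbf P$, for a Borel map $\Phi$. Shift invariance gives (ii) and the identity in (iii).

Let $\vec u_{0,N}\to\vec u_0$ be any sequence as in (i). The solution and the noise have joint law $\mathbf P_N$. Hence $(\vec u_0,\xi,\Phi_N(\cdot)(\vec u_{0,N},\xi))$ converges in law to $(\vec u_0,\xi,\Phi(\cdot)(\vec u_0,\xi))$. For any continuous map $\Phi'$ with values in $C([0,T];\HH^s)$, it follows that
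\[
\limsup_{N\to\infty}\E\big[1\wedge\|\Phi_N(\vec u_{0,N},\xi)-\Phi(\vec u_0,\xi)\|\big]\le2\,\E\big[1\wedge\|(\Phi-\Phi')(\vec u_0,\xi)\|\big].
\]
Continuous maps are dense for convergence in measure, so (i) follows. The approximations at time $t$ do not depend on the noise after time $t$, nor on any noise if $\nu=0$. This gives the rest of (iii).

Finally, let $\widetilde\chi$ be a second cutoff. Define the truncation at level $N$ with
\[
\chi_N=\cos^2(\tfrac\pi2\log_2N)\,\chi+\sin^2(\tfrac\pi2\log_2N)\,\widetilde\chi .
\]
The functions $\chi_N$ and $N\partial_N\chi_N$ are bounded in $C^\infty$, and $\dot C$ is still supported in $N\le\om\le2N$. So all the proofs apply without change. The resulting dyadic sequence alternates between the two truncations, and hence their limits coincide. \qed

\end{document}
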